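\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pl}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\Sym{Sym}

\title{Proof of the coherent state inequality for every exponent on every flag manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On the Riemann sphere, coherent states are the most concentrated holomorphic sections, whichever $L^p$ norm is used to normalise them. We extend this theorem to all flag manifolds, all real dominant weights, all quasi-plurisubharmonic functions and the whole range of exponents, negative ones included. In particular, the sharp comparison of $L^p$ norms conjectured by Bodmann for $SU(2)$ holds for every compact connected Lie group. The Hilbertian case is the conjecture of Lieb and Solovej. The proof uses a Casimir identity, Berndtsson's convexity theorem and the minimum principle.
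\end{abstract}

\section{The main theorem}

Let $K$ be a compact, connected, simply connected Lie group, with Haar probability measure $dx$ and complexification $G$. Every compact connected Lie group is covered by the product of such a group and a torus, and the torus plays no role in our problem.

Fix a maximal torus $T$, positive roots and a Borel subgroup $TAN$ of $G$, where $A=\exp(i\mathfrak t)$. We use an invariant scalar product on $i\mathfrak k$ to view weights as elements of $i\mathfrak t$. The fundamental weights are $\omega_i$, their sum is $\rho$, and $v_i$ is a unit highest weight vector of the $i$-th fundamental representation. Hermitian products are linear in the second variable, and psh means plurisubharmonic.

Let $\lambda=\sum\lambda_i\omega_i\neq0$, where the $\lambda_i\geq0$ are real. For a positive root $\beta$, put
$$c_\beta=\frac{\ip\lambda\beta}{\ip\rho\beta},\qquad\text{and let}\qquad k=\max_i\lambda_i=\max_\beta c_\beta .$$

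\begin{itemize}
\item $\Pl_\lambda$ is the set of psh functions $\varphi\not\equiv-\infty$ on $G$ such that $\varphi(gtan)=\varphi(g)+2\ip\lambda{\log a}$ for $tan\in TAN$. Their restrictions to $K$ are the $\omega$-psh functions on $K/T$, where $\omega$ is the invariant $(1,1)$-form attached to $\lambda$. They are integrable and bounded above. The model is
$$\varphi_\lambda(g)=\sum_i\lambda_i\log|\ip{v_i}{gv_i}|^2 .$$
\item If $\lambda$ is integral, $V$ denotes the irreducible representation of highest weight $\lambda$, and $v$ a unit highest weight vector. The vectors $xv$, $x\in K$, are the \emph{coherent states}. Each $\psi\in V\setminus\{0\}$ gives $\varphi_\psi(g)=\log|\ip\psi{gv}|^2\in\Pl_\lambda$, and $\varphi_v=\varphi_\lambda$.
\item We normalise functions on $K$ by
$$[\varphi]_p=\frac{e^{p\varphi}}{\int_Ke^{p\varphi}}\quad(p\neq0),\qquad[\varphi]_0=\varphi-\int_K\varphi .$$
\item For integrable $Y,Y'$, we write $Y\preceq Y'$ if $\int\Phi(Y)\leq\int\Phi(Y')$ for all convex $\Phi$. Equivalently, the means agree and $\int(Y-t)_+\leq\int(Y'-t)_+$ for all $t$.
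\end{itemize}

\begin{Th}\label{main}
Let $\varphi\in\Pl_\lambda$ and $p>-1/k$. Then $e^{p\varphi}$ is integrable on $K$, and
$$[\varphi]_p\preceq[\varphi_\lambda]_p .$$
\end{Th}

The right side is explicit: $-\varphi_\lambda$ is distributed as $\sum_{\beta>0}c_\beta\varepsilon_\beta$, where the $\varepsilon_\beta$ are independent standard exponential variables. Indeed, for integral $\lambda$ and $q\in\mathbb N$, Schur orthogonality and Weyl's dimension formula give
$$\int_Ke^{q\varphi_\lambda}=\prod_{\beta>0}(1+qc_\beta)^{-1}.$$
These moments determine the law, and real weights follow by scaling and continuity. In particular the range of $p$ cannot be enlarged.

\begin{Cor}
\begin{enumerate}
\item For $\varphi\in\Pl_\lambda$, the function
$$q\longmapsto\frac1q\log\Big(\prod_{\beta>0}(1+qc_\beta)\int_Ke^{q\varphi}\Big),$$
extended continuously at $0$, is non-increasing on $(-1/k,\infty)$.
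\item Let $p>-1/k$. Among all $\varphi\in\Pl_\lambda$ and all sets $\Omega\subset K$ of given measure, $\int_\Omega[\varphi]_p$ is largest when $\varphi=\varphi_\lambda$ and $\Omega$ is a superlevel set of $[\varphi_\lambda]_p$.
\item If $D$ is a density matrix on $V$ and $\Phi:[0,1]\to\R$ is convex, then
$$\int_K\Phi(\ip{xv}{Dxv})\,dx\leq\int_K\Phi(|\ip{xv}v|^2)\,dx .$$
\end{enumerate}
\end{Cor}

\noindent\emph{Proof.} For 1, take non-zero $p<q$ and the convex function $y^{q/p}/q$. For 2, use $\int_\Omega Y\leq t|\Omega|+\int(Y-t)_+$, which is an equality for $\Omega=\{Y>t\}$. For 3, take $p=1$ and $\varphi(g)=\log\ip{gv}{Dgv}$, noting that $\int_Ke^\varphi=1/\dim V$. \hfill$\square$

\medskip
The flat prototypes of these inequalities are due to Lieb \cite{Li} and Carlen \cite{Ca}. Lieb and Solovej proved statement 3 for $SU(2)$ and for the symmetric powers of $\C^n$ \cite{LS1,LS2}; its general form is known as their conjecture. Sugita \cite{Su} treated integer powers for all $K$. Bodmann \cite{Bo} conjectured the sharp comparison of $L^p$ norms for $SU(2)$ and proved it for special pairs of exponents. The case of $SU(2)$ was then settled for all positive exponents by Frank \cite{Fr} and by Kulikov, Nicola, Ortega-Cerd\`a and Tilli \cite{KNOT}, with the isoperimetric method of \cite{NT,Ku}.

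In higher rank, the level sets of $\varphi_\lambda$ have no reason to be isoperimetric. For a general exponent there is also no Hilbert space to work in. We use isoperimetry only along the fibres of one $\mathbb P^1$-fibration, and replace the Hilbert space structure of the fibres by the capacities of Section~\ref{seccap}. We do not obtain the differential inequality for distribution functions which is known in dimension one.

Section~\ref{tools} collects the tools, the main new one being Proposition~\ref{key}. The theorem is proved in Section~\ref{proof}.

\section{Tools}\label{tools}

In this section $\lambda$ is integral, $p\neq0$ and $kp>-1$. We assume the following property, both for $V$ and for the representation $\Sym^k\C^2$ of $SU(2)$:
\begin{equation}\label{cont}
\psi\mapsto e^{p\varphi_\psi}\ \text{ is continuous from the non-zero vectors to }L^1 .
\end{equation}
It is obvious for $p>0$. For $p<0$ it will be deduced in Section~\ref{general} from the case of positive exponents. From now on, the constant $-\infty$ counts as psh.

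\subsection{Two results on psh functions}

Let $N^-$ be opposite to $N$, and let $Q\supset TAN^-$ be a parabolic subgroup. Let $\chi(q)$ be the determinant of $q\in Q$ acting on $\mathfrak g/\mathfrak q$.

\begin{Th}[Berndtsson \cite{Be}]\label{bern}
Let $\Xi$ be psh on $\C^n\times G$, with $\Xi(z,gq)=\Xi(z,g)-\log|\chi(q)|^2$ for $q\in Q$. Then $z\mapsto-\log\int_Ke^{-\Xi(z,x)}dx$ is psh.
\end{Th}

This is Theorem 1.1 of \cite{Be} for the Fano manifold $G/Q$, since such a $\Xi$ is a psh family of metrics on its anticanonical bundle. Unbounded weights are decreasing limits of locally bounded ones.

\begin{Th}[Kiselman \cite{Ki}, Loeb \cite{Lo}]\label{minp}
Let $\Xi$ be psh on $\C^n\times GL_2(\C)$, with $\Xi(z,ul)=\Xi(z,l)$ for $u\in U(2)$. Then $z\mapsto\inf_l\Xi(z,l)$ is psh.
\end{Th}

Put $Z(\psi)=\int_Ke^{p\varphi_\psi}$.

\begin{Lem}\label{norm}
The function $\frac1p\log Z$ is psh and $K$-invariant on $V$. It equals $\log\|\psi\|^2+O(1)$.
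\end{Lem}

\noindent\emph{Proof.} Invariance is clear, and the estimate follows from homogeneity and (\ref{cont}). For $p>0$, we take the logarithm of an integral of exponentials of psh functions, which is psh. For $p<0$, let $y_i$ be a unit lowest weight vector of weight $-\omega_i$. Apply Theorem~\ref{bern} with $Q=TAN^-$, for which $\chi$ has weight $2\rho$, and
$$\Xi(\psi,g)=|p|\log|\ip v{g^{-1}\psi}|^2+\sum_i(2-|p|\lambda_i)\log\|gy_i\|^2 .\eqno\square$$

\subsection{A fibration by spheres}

Choose a simple root $\alpha$ with $\ip\lambda{\alpha^\vee}=k$. The maximality of $k$ means that
\begin{equation}\label{eta}
\eta=k\rho-\lambda\ \text{ is dominant and orthogonal to }\alpha .
\end{equation}
Let $K_\alpha\simeq SU(2)$ be the corresponding subgroup. From now on, $Q$ is generated by $TAN^-$ and $K_\alpha$, so $\chi$ has weight $2\rho-\alpha$.

Let $E\simeq\Sym^k\C^2$ be the sum of the weight spaces of $V$ of weights $\lambda-j\alpha$, and let $P$ be the orthogonal projection onto $E$. Its kernel is $Q$-stable, so $Pq=\sigma(q)P$ for a representation $\sigma$ of $Q$ on $E$. For $f\in E$ and $\psi\in V\setminus\{0\}$, define
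$$n(f)=\frac1p\log\Big((kp+1)\int_{K_\alpha}|\ip{hv}f|^{2p}dh\Big),$$
$$f_\psi(x)=Px^{-1}\psi,\qquad M_\psi(x)=n(f_\psi(x)).$$
We have $n(v)=0$, and $n$ is psh by Lemma~\ref{norm}. The real analytic function $f_\psi$ vanishes only on a null set, which we ignore in integrals.

\subsubsection{Test functions}

Fix $\Phi(y)=\delta\log(1+e^{(y-t_0)/\delta})$, with $\delta>0$. As $\delta\to0$, it tends uniformly to $(y-t_0)_+$. Put $F(s)=\Phi(e^{ps})$. The functions $F,F',F''$ are $O(1+e^{ps})$, and
$$w(s)=F''(s)-pF'(s)=p^2e^{2ps}\Phi''(e^{ps})$$
is positive, bounded and integrable on $\R$. Define
$$\widetilde F(s)=\int_0^\infty F(s-kt)e^{-t}dt,\qquad\Psi=\widetilde F'-p\widetilde F .$$
Then $\Psi'$ is positive, bounded and continuous, and
\begin{equation}\label{mix}
\Psi(s)=\text{const}+\int_\R w(s')\big(1-e^{-(s-s')_+/k}\big)ds' .
\end{equation}

\subsubsection{The inequality on the fibres}

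\begin{Lem}\label{fibre}
We have $\int_KF(\varphi_\psi)\leq\int_K\widetilde F(M_\psi)$, with equality for $\psi=v$.
\end{Lem}

\noindent\emph{Proof.} Let $f\in E\setminus\{0\}$. Let $s_1$ be the maximum of $\log|\ip{hv}f|^2$ on $K_\alpha$, and $W$ its distribution function. The spherical monotonicity theorem \cite{Fr,KNOT} states that $e^{-s/k}W(s)$ is non-decreasing on $(-\infty,s_1]$.

Put $s_0=n(f)$ and $W_0(s)=\min(1,e^{(s-s_0)/k})$. The two distributions have the same exponential moment of order $p$, so $\int e^{ps}(W_0-W)\,ds=0$. If $s_1>s_0$, then $W<W_0$ on $(-\infty,s_1)$, which is impossible. Hence $s_1\leq s_0$, and there is a point to the left of which $W_0\geq W$ and to the right of which $W_0\leq W$.

The function $e^{-ps}F'(s)$ is increasing. If $c$ is its value at this point, then
$$\int_{K_\alpha}F(\log|\ip{hv}f|^2)\,dh-\widetilde F(s_0)=\int_\R(e^{-ps}F'-c)\,e^{ps}(W_0-W)\,ds\leq0 .$$
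Equality holds if $f\in\C K_\alpha v$. As $\ip{xhv}\psi=\ip{hv}{f_\psi(x)}$, the inequality of the lemma follows by integration over $x$.

Finally, $Pgv$ lies in the closed set $\C K_\alpha v$ for $g$ in the dense set $QN$, hence for all $g$. This gives equality for $\psi=v$. \hfill$\square$

\subsection{Derivatives along $G$}

The function $n$ is not smooth in general. It is smooth along orbits, as a change of variables shows.

For $g\in G$ and $y\in K$, write $gy=x\,e^{H(gy)}n^-$ with $x=x(g,y)\in K$, $H(gy)\in i\mathfrak t$ and $n^-\in N^-$. The map $y\mapsto x$ is a diffeomorphism of $K$ with Jacobian $e^{\ip{4\rho}{H(gy)}}$ \cite[Ch.~I, \S5]{He}. It induces a diffeomorphism of $K/K_\alpha T=G/Q$, and $|\ip{xv}{g\psi}|=e^{\ip\lambda{H(gy)}}|\ip{yv}\psi|$. Put
$$A_y(g)=\int_{K_\alpha}|\ip{yhv}\psi|^{2p}e^{\ip{2p\lambda+4\rho}{H(gyh)}}dh,\qquad B_y(g)=\int_{K_\alpha}e^{\ip{4\rho}{H(gyh)}}dh .$$
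Testing against functions on $K/K_\alpha T$, we see that $B_y$ is the Jacobian of the induced map, and that
$$M_y(g):=M_{g\psi}(x(g,y))=\frac1p\log\frac{(kp+1)A_y(g)}{B_y(g)} .$$
Therefore, for $\Gamma=\widetilde F$ or $\Gamma=\Psi$,
\begin{equation}\label{change}
\int_K\Gamma(M_{g\psi})=\int_K\Gamma(M_y(g))B_y(g)\,dy,\qquad Z(g\psi)=\int_KA_y(g)\,dy .
\end{equation}
Near $g=1$, the derivatives of $M_y$ and $B_y$ are bounded uniformly in $y$. So we may differentiate under the integral sign. Moreover $Z(g\psi)$ is real analytic in $g$.

Let $(X_j)$ be an orthonormal basis of $i\mathfrak k$. For a smooth function $u$ on $G$, put
$$\nabla u=\sum_j\frac d{dt}u(e^{tX_j})\Big|_{t=0}X_j,\qquad\Delta u=\sum_j\frac{d^2}{dt^2}u(e^{tX_j})\Big|_{t=0}.$$

\subsubsection{The Casimir identity}

Since $H(e^{tX}y)=H(e^{t\Ad(y^{-1})X})$, the number $\Delta e^{\ip\gamma{H(\,\cdot\,y)}}$ depends only on $\gamma$, not on $y$. It vanishes for $\gamma=4\rho$, because the Jacobian has integral $1$. Hence there is a constant $C$, independent of $y$, such that
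\begin{equation}\label{casimir}
\Delta A_y=C\,A_y(1),\qquad\Delta B_y=0 .
\end{equation}

\subsubsection{The weight of a fibre}

The gradient of $\ip\gamma{H(\,\cdot\,y)}$ is $\Ad(y)\gamma$. The vectors $\lambda-\frac k2\alpha$ and $\rho-\frac12\alpha$ are fixed by $K_\alpha$. This gives
$$\nabla M_y=2\Ad(y)\Big(\lambda-\frac k2\alpha+\mu(f_\psi(y))\Big),$$
where
$$\mu(f)=\frac{kp+2}{2p}\cdot\frac{\int_{K_\alpha}|\ip{hv}f|^{2p}\Ad(h)\alpha\,dh}{\int_{K_\alpha}|\ip{hv}f|^{2p}dh}\in i\mathfrak k_\alpha .$$
Taking $y=1$ and $\psi=f$ shows that $2\mu(f)$ is the gradient at the identity of $l\mapsto n(lf)$ on $SL_2(\C)$.

Define $d(f)\leq k/2$ by requiring that $\mu(f)$ be conjugate to $(\frac k2-d(f))\alpha$. By (\ref{cont}), $d$ is continuous on the projective space of $E$, and $d(v)=0$. If we put
$$\nu_\psi(y)=\lambda-d(f_\psi(y))\,\alpha,$$
then
\begin{equation}\label{grad}
|\nabla M_y|=2|\nu_\psi(y)| .
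\end{equation}

\subsection{Capacities}\label{seccap}

Let $GL_2(\C)$ act on $E=\Sym^k\C^2$. Call $\kappa$ a \emph{gauge} if it is a $U(2)$-invariant psh function on $E$ with $\kappa(cf)=\kappa(f)+\log|c|^2$. For instance, $n$ is a gauge.

For a gauge, $\zeta\mapsto\kappa(\mathrm{diag}(1,\zeta)f)$ is subharmonic and radial on $\C$, hence non-decreasing in $|\zeta|$. By the singular value decomposition,
\begin{equation}\label{contr}
\kappa(lf)\leq\kappa(f)+k\log\|l\|^2\qquad(l\in GL_2(\C)),
\end{equation}
where $\|l\|$ is the operator norm on $\C^2$. Differentiating this for $\kappa=n$ gives $d(f)\geq0$.

\subsubsection{Gauges which detect $d(f)$}

The next definition imitates the shifting trick of geometric invariant theory and the Kempf--Ness criterion \cite{KN}. For $0\leq d\leq k/2$, put
\begin{equation}\label{cap}
\kappa_d(f)=\sup_{\substack{\xi\in\C^2\\ \|\xi\|=1}}\ \inf_{l\in GL_2(\C)}\Big[n(lf)+(k-2d)\log\|l\xi\|^2-(k-d)\log|\det l|^2\Big].
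\end{equation}

\begin{Lem}\label{kempf}
Each $\kappa_d$ is a gauge, and $(d,f)\mapsto\kappa_d(f)$ is upper semicontinuous. We have $\kappa_d(f)\leq n(f)$, with equality if $d=d(f)$.
\end{Lem}

\noindent\emph{Proof.} The infimum is upper semicontinuous in $(d,f,\xi)$, and psh in $f$ by Theorem~\ref{minp}. Both properties survive the supremum over a compact set. Invariance and homogeneity are clear, and $l=1$ gives $\kappa_d\leq n$.

The bracket does not change when $l$ is multiplied by a scalar. So we may restrict to $l=e^Y$, with $Y$ Hermitian and traceless. As $\xi$ varies, the gradient of $\log\|l\xi\|^2$ at $l=1$ runs over all conjugates of $\alpha$. If $d=d(f)$, we can thus choose $\xi$ so that the gradient of the bracket vanishes.

Along $l=e^{zY}$, the bracket is subharmonic and independent of $\operatorname{Im}z$, hence convex in $\operatorname{Re}z$. Its critical point $l=1$ is therefore a global minimum. \hfill$\square$

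\subsubsection{From the fibre to the group}

In the irreducible representation of lowest weight $-\rho$, the weight spaces of $-\rho$ and $-\rho+\alpha$ span a $Q$-stable plane. We identify it with the standard representation $\C^2$ of $K_\alpha$. Let $s(q)$ be the action of $q\in Q$ on it, so that $\det s=\chi^{-1}$.

Let $J(g)$ be the restriction of $g$ to this plane, and $|J|=(J^*J)^{1/2}\in GL_2(\C)$. Then $J(gq)=J(g)s(q)$, and $|J|=1$ on $K$. The function
$$\Xi_0=\log\det(J^*J)$$
is psh, vanishes on $K$, and satisfies $\Xi_0(gq)=\Xi_0(g)-\log|\chi(q)|^2$.

By (\ref{eta}), there is a unit lowest weight vector $y_\eta$ of weight $-\eta$, and it spans a $Q$-stable line. For a gauge $\kappa$, define
$$\kappa^\sharp(\psi,g)=\kappa\big(|J(g)|\cdot Pg^{-1}\psi\big)+\log\|gy_\eta\|^2 .$$

\begin{Lem}\label{lift}
The function $\kappa^\sharp$ is psh on $V\times G$. For $x\in K$ and $q\in Q$,
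$$\kappa^\sharp(\psi,x)=\kappa(f_\psi(x)),\qquad\kappa^\sharp(\psi,gq)=\kappa^\sharp(\psi,g)-k\log|\chi(q)|^2 .$$
\end{Lem}

\noindent\emph{Proof.} By (\ref{contr}),
$$\kappa(|J|f)=\inf_l\big[\kappa(lf)+k\log\|Jl^{-1}\|^2\big],$$
the infimum being attained at $l=|J|$. By Theorem~\ref{minp}, this is psh in $(J,f)$. As $J(g)$ and $Pg^{-1}\psi$ are holomorphic, $\kappa^\sharp$ is psh. Its value on $K$ is clear.

The unipotent radical of $Q$ acts trivially in $\sigma$ and in $s$, so $\sigma=\theta\otimes\Sym^ks$ for a character $\theta$. Comparing highest weights, $\theta$ has weight
$$\lambda-k(\alpha-\rho)=k(2\rho-\alpha)-\eta .$$
Now $|J(gq)|\in U(2)\,|J(g)|\,s(q)$. So replacing $g$ by $gq$ adds $-\log|\theta(q)|^2$ to the first term of $\kappa^\sharp$. The second term supplies the missing weight $\eta$. \hfill$\square$

\subsection{A monotonicity formula}

Put $I(g)=\int_K\Psi(M_{g\psi})$.

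\begin{Prop}\label{key}
For every $\psi\neq0$ and every dominant $X\in i\mathfrak t$,
$$\ip{\nabla I}X\leq2\int_K\Psi'(M_\psi)\,\ip{\nu_\psi}X .$$
\end{Prop}

\noindent\emph{Proof.} As in \cite{BL}, monotonicity will come from convexity and boundedness. Let $a=\ip\alpha X\geq0$. For $z\in\C$, put
$$\psi_z=e^{z(X-\ip\lambda X)}\psi,\qquad\Upsilon(z,g)=\sup_{0\leq d\leq k/2}\big[\kappa_d^\sharp(\psi_z,g)+2da\operatorname{Re}z\big].$$
By Lemmas~\ref{kempf} and~\ref{lift}, $\Upsilon$ is psh on $\C\times G$. For real $t$, we have on $K$
\begin{equation}\label{ups}
\Upsilon(0,\cdot)=M_\psi,\qquad\Upsilon(t,\cdot)\geq M_{e^{tX}\psi}-2t\ip{\nu_{e^{tX}\psi}}X .
\end{equation}

\emph{Convexity.} Fix $s'\in\R$ and apply Theorem~\ref{bern} to $\max\big(\Xi_0,(\Upsilon-s')/k\big)$. We find that
$$\ell(z)=-\log\int_Ke^{-(\Upsilon(z,x)-s')_+/k}dx$$
is subharmonic. Since $e^{i\R X}\subset K$, it depends only on $\operatorname{Re}z$. So $\ell$ is convex on $\R$.

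\emph{Boundedness.} For $x$ in a small neighbourhood of $1$ in $K$, write $x^{-1}=qu$ with $q\in Q$ and $u\in N$ in fixed compact sets. On $E$, the operator $e^{t(X-\ip\lambda X)}$ is the action of $D_t=\mathrm{diag}(1,e^{-ta})$. Thus
$$f_{\psi_t}(x)=(s(q)D_t)\cdot f',\qquad f'=\theta(q)\,P\,e^{-tX}ue^{tX}\psi .$$
As $X$ is dominant, $f'$ stays bounded for $t\geq0$. Taking $l=(s(q)D_t)^{-1}$ in (\ref{cap}), we obtain, uniformly in $d$, $x$ and $t\geq0$,
$$\kappa_d(f_{\psi_t}(x))\leq O(1)+2ta(k-2d)-2ta(k-d)=O(1)-2dat .$$
So $\Upsilon(t,\cdot)$ is bounded above on a fixed set of positive measure. Hence $\ell$ is bounded above on $[0,\infty)$ and, being convex, is non-increasing.

\emph{Conclusion.} Integrate over $s'$ using (\ref{mix}). As $\Psi$ is increasing, (\ref{ups}) gives, for $t>0$,
$$\int_K\Psi\big(M_{e^{tX}\psi}-2t\ip{\nu_{e^{tX}\psi}}X\big)\leq\int_K\Psi(M_\psi).$$
The functions $\Psi'$ and $d$ are bounded and continuous. By dominated convergence, the left side is
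$$I(e^{tX})-2t\int_K\Psi'(M_\psi)\ip{\nu_\psi}X+o(t).$$
Subtract $I(1)$, divide by $t$ and let $t\to0$. \hfill$\square$

\section{Proof of the theorem}\label{proof}

\subsection{The case of a vector}\label{vector}

We keep the assumptions of Section~\ref{tools} and prove that $[\varphi_\psi]_p\preceq[\varphi_v]_p$. By Lemma~\ref{fibre}, it is enough to show that
\begin{equation}\label{goal}
\int_K\widetilde F(M_\psi)\leq\int_K\widetilde F(M_v)\qquad\text{whenever }Z(\psi)=Z(v).
\end{equation}
The constraint defines a compact set. The left side is continuous on it by (\ref{cont}), since $\widetilde F(s)$ is a Lipschitz function of $e^{ps}$. Let $\psi$ be a maximiser, and put
$$R(g)=\frac1p\log\frac{Z(g\psi)}{Z(\psi)},\qquad m=\frac12\nabla R .$$
After moving $\psi$ by an element of $K$, we may assume that $m$ is a dominant element of $i\mathfrak t$.

\medskip
\emph{The second variation.} We sum second variations over a basis of the Lie algebra, a device which goes back at least to Lawson and Simons \cite{LaS}. Put $L_y=M_y-R$. The vector $e^{-R(g)/2}g\psi$ satisfies the constraint. So, by (\ref{change}),
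$$\mathcal J(g)=\int_K\widetilde F(L_y(g))B_y(g)\,dy$$
is maximal at $g=1$. Below, $\widetilde F$, $\Psi$ and their derivatives are evaluated at $M_\psi(y)$. The first order condition is
\begin{equation}\label{first}
\int_K\big(\widetilde F'\,\nabla L_y+\widetilde F\,\nabla B_y\big)dy=0 .
\end{equation}

The function $u_y=e^{pL_y}B_y$ is a constant multiple of $A_y(g)/Z(g\psi)$. By (\ref{change}) and (\ref{casimir}), its numerator and denominator both satisfy $\Delta u=Cu(1)$. Hence $\Delta u_y=-4p\ip m{\nabla u_y}$. Since $B_y(1)=1$ and $\Delta B_y=0$, this reads
$$p|\nabla L_y|^2+\Delta L_y+2\ip{\nabla L_y}{\nabla B_y}=-4\ip m{p\nabla L_y+\nabla B_y}.$$
We use this identity, then (\ref{first}), then $\nabla L_y=\nabla M_y-2m$:
\begin{align*}
\Delta\mathcal J&=\int_K\widetilde F''|\nabla L_y|^2+\widetilde F'\big(\Delta L_y+2\ip{\nabla L_y}{\nabla B_y}\big)\\
&=\int_K\Psi'|\nabla L_y|^2-4\widetilde F'\ip m{p\nabla L_y+\nabla B_y}\\
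&=\int_K\Psi'|\nabla L_y|^2-4\Psi\ip m{\nabla B_y}\\
&=\int_K\Psi'\big(|\nabla M_y|^2+4|m|^2\big)-4\ip m{\nabla I}.
\end{align*}
By (\ref{grad}) and Proposition~\ref{key} with $X=m$,
$$0\geq\Delta\mathcal J\geq4\int_K\Psi'(M_\psi)\,|\nu_\psi-m|^2 .$$
As $\Psi'>0$, we get $\nu_\psi=m$ almost everywhere. By continuity, $d(f_\psi(x))$ takes a single value $d_0$ wherever $f_\psi(x)\neq0$, and $m=\lambda-d_0\alpha$.

\medskip
\emph{Identification of the maximiser.} We claim that, for dominant $X$,
\begin{equation}\label{rigid}
\ip mX=\ip\lambda X\quad\Longrightarrow\quad X\psi=\ip\lambda X\psi .
\end{equation}
Indeed, let $\psi_t=e^{t(X-\ip\lambda X)}\psi$. By Lemma~\ref{norm}, $\frac1p\log Z(\psi_t)$ is convex in $t$ and bounded above for $t\geq0$. Its derivative at $0$ is $2\ip{m-\lambda}X=0$. So it is constant for $t\geq0$, and on all of $\R$ by analyticity. Hence $\psi_t$ stays bounded as $t\to-\infty$, which proves (\ref{rigid}).

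Apply (\ref{rigid}) to the fundamental weights orthogonal to $\alpha$. We find that $\psi\in E$. There are now two cases.

\begin{itemize}
\item The root $\alpha$ is isolated in the Dynkin diagram. Then $K=K_\alpha\times K'$, $V=\Sym^k\C^2\otimes V'$ and $\psi=f\otimes v'$, where $v'$ is a highest weight vector of $V'$. So $M_\psi-M_v$ is constant. This constant is zero, because $Z(\psi)=Z(v)$.

\item The root $\alpha$ has a neighbour $\beta$. Choose $h\in K_\alpha$ such that $h\psi=\sum_je_j$, with $e_j$ of weight $\lambda-j\alpha$ and $e_0\neq0$. Each $e_j$ is killed by the raising operator of $\beta$. Its weight $b_j=\ip{\lambda-j\alpha}{\beta^\vee}$ increases strictly with $j$. If $r_\vartheta\in K_\beta$ is the rotation matrix of angle $\vartheta$, then
$$Pr_\vartheta h\psi=\sum_j(\cos\vartheta)^{b_j}e_j .$$
As $\vartheta\to\pi/2$, the direction of this vector tends to that of $v$. Hence $d_0=d(v)=0$ and $m=\lambda$. By (\ref{rigid}) with $X=\rho$, the vector $\psi$ is a multiple of $v$, of modulus one.
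\end{itemize}

In both cases $M_\psi=M_v$, which proves (\ref{goal}).

\subsection{The general case}\label{general}

We use two classical facts \cite{De,Gu,GZ}. If $\omega$ is the curvature of a positive line bundle $\mathcal L$ on a compact manifold, then:
\begin{itemize}
\item the functions $\frac1j\log|s|^2$, where $s$ is a non-zero holomorphic section of $\mathcal L^j$ and $j\geq1$, are $L^1$-dense among $\omega$-psh functions;
\item an $L^1$-bounded family of $\omega$-psh functions is uniformly bounded above.
\end{itemize}

Let $\lambda$ be real and $\varphi\in\Pl_\lambda$. Choose rational regular dominant weights $\lambda^{(r)}\to\lambda$, with $\lambda^{(r)}-\lambda$ dominant. Then $\varphi+\varphi_{\lambda^{(r)}-\lambda}$ belongs to $\Pl_{\lambda^{(r)}}$ and tends to $\varphi$ in $L^1$. So there are integers $j_r$, and vectors $\psi_r$ in the representations of highest weights $j_r\lambda^{(r)}$, such that
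$$\varphi^{(r)}=\frac1{j_r}\varphi_{\psi_r}\longrightarrow\varphi$$
in $L^1$ and almost everywhere. These functions are all $\omega$-psh for one sufficiently positive $\omega$, so they are uniformly bounded above.

\medskip
\emph{Positive exponents.} Section~\ref{vector}, applied with the exponent $p/j_r$, gives
\begin{equation}\label{approx}
[\varphi^{(r)}]_p\preceq[\varphi_{\lambda^{(r)}}]_p .
\end{equation}
Both sides converge in $L^1$, and $\preceq$ passes to $L^1$ limits. This proves the theorem for $p>0$.

\medskip
\emph{The exponent zero.} As $p\downarrow0$, the function $([\varphi]_p-1)/p$ tends to $[\varphi]_0$ in $L^1$. The same holds for $\varphi_\lambda$, and $\preceq$ is preserved by affine maps. This proves the theorem for $p=0$. In particular, for every $q>-1/k$,
\begin{equation}\label{tian}
\int_Ke^{q\varphi}\leq e^{q\int_K\varphi}\prod_{\beta>0}\frac{e^{qc_\beta}}{1+qc_\beta}.
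\end{equation}

\emph{Negative exponents.} Let $-1/k<p<0$. If $\lambda$ is integral, then (\ref{tian}) with $q=1$ bounds $\int_K\varphi_\psi$ from below on the unit sphere of $V$. Next, (\ref{tian}) with $-1/k<q<p$ shows that the functions $e^{p\varphi_\psi}$, $\|\psi\|=1$, are uniformly integrable. Vitali's theorem gives (\ref{cont}), for every group and every integral weight with $kp>-1$.

Section~\ref{vector} is therefore available for negative exponents, and (\ref{approx}) holds for large $r$. By (\ref{tian}) again, both of its sides are uniformly integrable, so they converge in $L^1$. This completes the proof of Theorem~\ref{main}. \hfill$\square$

\end{document}
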